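\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\nin}{\noindent}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\C}{{\mathbf C}}
\newcommand{\D}{{\mathbf D}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\mw}{{\textstyle\bigwedge}}
\begin{document}
\title[Optimal semi-positivity theorems]{Optimal semi-positivity theorems without monodromy or normal crossing assumptions}
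\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For an arbitrary projective morphism to a smooth quasi-projective variety, we bound the failure of local freeness and of semi-positivity for the higher direct images of relative dualizing sheaves and for the direct images of relative log pluricanonical sheaves. The bound along a curve depends only on the Harder--Narasimhan polygon of its normal bundle and on the log canonical threshold of a single fiber, and it is optimal. It follows that these sheaves are always semi-positive if the tangent bundle of the base is nef. The proof rests on a degree inequality valid for every mixed Hodge module and every step of its Hodge filtration. The semi-positivity theorem of Fujino, Fujisawa, and Saito is a special case of this inequality.
\end{abstract}
\maketitle

\centerline{\bf Introduction}
\bs\nin
Let $Y$ be a smooth complex variety of dimension $n$, let $(X,\Delta)$ be a semi-log canonical (slc) pair with $\Q$-coefficients, and let $f:X\to Y$ be a projective morphism, not necessarily surjective. For a closed point $y\in Y$ with maximal ideal $\mm_y$, set
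$$\nu(y):=n-\max\{c\in[0,n]\mid(X,\Delta,(\mm_y\OO_X)^c)\ \text{is slc}\},$$
where $\nu(y)=n$ if a component of $X$ is mapped to $y$. We have $\nu(y)=0$ if $f$ is locally stable over $y$, that is, if the pair remains slc after adding the pull-backs of $n$ coordinate hypersurfaces through $y$.
\sk
Throughout, $C$ is a smooth connected projective curve. A non-constant morphism $g:C\to Y$ has a normal bundle $N_g:=(g^*\Theta_Y/\Theta_C)/\text{torsion}$ of rank $n-1$. If $N$ is a vector bundle of rank $r$ on $C$ with Harder--Narasimhan slopes $d_1\le\dots\le d_r$, repeated according to the ranks, set
$$P_N(t):=\min\bigl\{\textstyle\sum_iw_id_i\mid w\in[0,1]^r,\ \sum_iw_i=t\bigr\}\qquad(0\le t\le r),$$
$$\beta_N(\nu):=\min\{P_N(t)\mid 0\le t\le\min(\nu,r)\}\qquad(\nu\ge0).$$
So $P_N$ is the convex polygon with vertices $(k,d_1+\dots+d_k)$. For a coherent sheaf on $C$, let $\mu_{\min}$ be the least slope of its torsion-free quotient ($+\infty$ for a torsion sheaf). A coherent sheaf on a projective variety is {\it semi-positive}, or nef, if all its pull-backs to curves have $\mu_{\min}\ge0$. Our main result is as follows.
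\ms\nin
{\bf Theorem~1.} {\it Assume $Y$ is quasi-projective, and let $\FF$ and $m$ be given in one of the following ways.
\sk
{\rm(a)} $(X,\Delta)$ is a reduced simple normal crossing pair, $\FF=R^if_*\omega_{X/Y}(\Delta)$ for some $i\ge0$, and $m=1$.
\sk
{\rm(b)} $m$ is any positive integer and $\FF=f_*L$, where $L$ is an invertible sheaf with $L^e\cong\OO_X(em(K_{X/Y}+\Delta))$ for some $e>0$.
\sk\nin
Then for every $y\in Y$ and every non-constant $g:C\to Y$ with $y\in g(C)$, we have
$$\pd_{\OO_{Y,y}}\FF_y\le\nu(y),\qquad\mu_{\min}(g^*\FF)\ge m\,\beta_{N_g}(\nu(y)).$$}
\nin
Here $\pd$ is the projective dimension, and the first inequality does not require a curve through $y$. Nothing is assumed about the discriminant of $f$, the local monodromies, the images of the strata, or the position of the curve.
\ms\nin
{\bf Corollary~1.} {\it The sheaf $\FF$ is locally free at every point where $\nu<1$. Its pull-back $g^*\FF$ is semi-positive if $N_g$ is nef, or if $\nu$ vanishes at one point of $g(C)$. In particular, $\FF$ is locally free and semi-positive if $Y$ is projective and $f$ is locally stable.}
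\ms\nin
{\bf Corollary~2.} {\it Assume $Y$ is projective. If $\Theta_Y$ is nef, then $\FF$ is semi-positive. If $\Omega_Y^1$ is nef, then $\FF\otimes\omega_Y^m$ is semi-positive.}
\ms
The semi-positivity theorem goes back to Fujita [Ft] and Kawamata [Kaw]. In case (a) it was proved in [FF], [FFS] under three hypotheses: all strata dominate $Y$, the discriminant has normal crossings, and the local monodromies are unipotent. It fails without the last one [FFS, Remark~4.6(v)]. In that example $\deg N_g=-2$ and $\nu=1/2$, and the bound $-1$ of Theorem~1 is attained.
\sk
The work closest to ours is that of Yun [Yu], who removed the unipotence hypothesis for a polarized complex variation of Hodge structure outside a {\it simple normal crossing} divisor $\sum E_j$. His bound is expressed by the residues and the numbers $\deg g^*E_j$. For an arbitrary discriminant he obtains semi-positivity on the curves not contained in it and on smooth complete intersections of ample divisors. The main point of Theorem~1 is that the curve may lie in arbitrary singularities of the discriminant, where no such residues are available and $\FF$ need not be locally free.
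\sk
The last assertion of Corollary~1 is related to the results of [Fn3] on stable families and of [FT] on adjoint bundles. With [AK], it gives Fujino's conjecture [Fn2, Conjecture~3.8] on pluricanonical direct images; see (5.3). That was proved in [Fn1] when the geometric generic fiber has a good minimal model, and no minimal model is used here. For cases of Corollary~2 on projective spaces and abelian varieties, see [PS], [PPS].
\sk
We deduce Theorem~1 from a statement on mixed Hodge modules. For a filtered left $\DD_Y$-module $(M,F)$, set
$$Q_pM:=F_pM/(F_1\DD_Y\cdot F_{p-1}M).$$
This is the cokernel of the Higgs field, and equals $F_pM$ for the first non-zero step of $F$. Let $V$ be the filtration of Kashiwara and Malgrange along the smooth part of $g(C)$, indexed increasingly so that $\theta+t$ is nilpotent on $\Gr^V_t$ for an Euler field $\theta$; see (1.1). Given an invertible sheaf $\LL$ on $C$, the {\it order} $\ord\varphi$ of a non-zero morphism $\varphi:g^*Q_pM\to\LL$ is the least $t$ such that $\varphi$ does not vanish on $F_pM\cap V_tM$.
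\ms\nin
{\bf Theorem~2.} {\it Let $(M,F)$ underlie a mixed Hodge module on $Y$, and let $g:C\to Y$ be non-constant. For every $p$ and every non-zero $\varphi:g^*Q_pM\to\LL$, we have}
$$0\le\ord\varphi\le n-1,\qquad\deg\LL\ge P_{N_g}(\ord\varphi).$$
\sk
For an admissible variation with unipotent monodromies around a normal crossing divisor, the order is always $0$. We thus recover [FFS, Theorem~3], and also its analogue for the Higgs field due to Zuo and Brunebarbe [Zuo], [Br]; see (2.4). The inequalities above cannot be improved:
\ms\nin
{\bf Theorem~3.} {\it Let $Y$ be the total space of a vector bundle $N$ of rank $n-1$ on $\PP^1$, let $g$ be the zero section, and let $t\in[0,n-1]$ be rational.
\sk
{\rm(i)} If $P_N(t)$ is an integer, then equality holds in Theorem~$2$ for some $M$ and some $\varphi$ of order $t$.
\sk
{\rm(ii)} If $N$ has no positive slope and $mt$ is an integer, then there is an example of {\rm(b)} with $\nu(y)=t$ and $\pd\FF_y=\lfloor t\rfloor$ for all $y\in g(\PP^1)$, and with $\mu_{\min}(g^*\FF)=m\,\beta_N(t)$.}
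\ms
To prove Theorem~2, we specialize $M$ to the normal bundle of the graph of $g$, and then to the graded bundle of a flag. The singularities become normal crossings in the limit, and $\varphi$ survives each step. Case (b) of Theorem~1 uses the method of Viehweg and of Popa and Schnell [PS], in which sections of $\FF^{\otimes k}$ supply a boundary. Such sections exist here only along the curve, and we extend them by passing to an affine bundle.
\sk
Section~1 collects what we need on the filtration $V$ and on curves. Theorem~2 is proved in Section~2, and the two cases of Theorem~1 in Sections~3 and~4. Section~5 treats Theorem~3 and the corollaries.

\bs\bs
\centerline{\bf 1. The filtration $V$ and degrees on curves}
\bs\nin
This section is preparatory. We work with algebraic left $\DD$-modules, and with mixed Hodge modules over $\Q$ or $\R$ as in [Sa1], [Sa2], so that local monodromies are quasi-unipotent. We call $(M,F)$ {\it of Hodge type} if, up to a shift of $F$, it is a direct factor of the filtered $\DD$-module of a mixed Hodge module. This property is stable under smooth pull-back.
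\ms\nin
{\bf 1.1.~The filtration $V$.}
Let $(M,F)$ be of Hodge type on a smooth variety $S$. Let $Z\subset S$ be a smooth closed subvariety of codimension $r$ with ideal $I_Z$, locally generated by coordinates $x_1,\dots,x_r$, and put $\theta=\sum_{i\le r}x_i\dd_i$. Filter $\DD_S$ by giving $x_i$ degree $-1$ and $\dd_i$ degree $1$ for $i\le r$. The filtration $V_tM$ $(t\in\Q)$ along $Z$ is the unique discrete good filtration with $\theta+t$ nilpotent on $\Gr^V_tM$. It is preserved by $\DD$-linear maps. Our $V_t$ is the $V^{r-t}$ of [BMS], [CD]. We write $F_pV_t=F_pM\cap V_tM$, and use the following facts.
\sk
(V1) Let $G$ be a finite set of sections with $b(\theta)G\subset V_{-1}\DD_S\cdot G$, where all roots of the polynomial $b$ are $\ge-t$. Then $G\subset V_tM$. Indeed, otherwise the least $\alpha$ with $G\subset V_\alpha M$ satisfies $\alpha>t$ and $b(-\alpha)=0$.
\sk
(V2) The filtered module $\Gr^V(M,F)=\bigoplus_t\Gr_t^V(M,F)$ is of Hodge type on the total space of the normal bundle of $Z$. This is the Verdier specialization; see [Sa2, 2.30], [BMS, 1.3], [CD, 2.4].
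\sk
(V3) For $t<0$ and any $p$, the Koszul complex of $x_1,\dots,x_r$
$$0\to\mw^r\C^r\otimes F_pV_{t+r}\to\cdots\to\C^r\otimes F_pV_{t+1}\to F_pV_t\to0$$
is exact [CD, Theorem~1.1]. In particular $F_pV_t\subset I_ZF_pM$ for $t<0$.
\sk
(V4) Let $r=1$, with $x_1$ fixed and $j:S\setminus Z\to S$ the inclusion. Then $\Gr^V_t(M,F)$ is of Hodge type on $Z$ for $t\in[0,1]$, being a direct factor of the nearby or vanishing cycles. By [Sa1, 3.2.1--2] we have
$$\dd_1(F_p\Gr^V_t)=F_{p+1}\Gr^V_{t+1}\quad(t>0),\qquad F_pV_{<1}=V_{<1}\cap j_*j^*F_pM.$$
If $S$ is a curve, $V_{<1}M$ is the Deligne lattice whose residue has eigenvalues in $(-1,0]$.
\ms\nin
{\bf 1.2.~Neutral vector fields.}
A vector field $\xi$ on an open subset of $S$ is called {\it neutral} for $M$ if, on this subset, $M$ is the pull-back of a module of Hodge type by a smooth morphism to whose fibers $\xi$ is tangent.
\sk
Suppose $\xi$ is neutral and not tangent to $Z$ at $o\in Z$. Straightening $\xi$, we get an isomorphism of analytic germs
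$$(S,Z,M)\cong(\C\times S_0,\ \{0\}\times Z_0,\ \OO_\C\boxtimes M_0)\quad\text{with}\quad\xi=\dd/\dd z,$$
where $z$ is the coordinate of $\C$. Then
$$V_tM=\textstyle\sum_{k\ge0}z^k\,\OO_S\cdot V_{t+k}M_0,\leqno(1.2.1)$$
since the right side has the defining properties of $V$. So $\Gr^VM=\C[z]\otimes\Gr^VM_0$ analytically. Hence the class of $\xi$ in the normal bundle of $Z$, viewed as a fiberwise constant vector field, acts locally nilpotently on the stalk of $\Gr^VM$ at $o$.
\ms
The only positivity that we use is the following form of the classical theorem on curves.
\ms\nin
{\bf 1.3.~Lemma.} {\it Let $(H,F)$ be a direct factor of the filtered connection of an admissible variation of mixed Hodge structure on a dense open subset $C^\circ\subset C$. For $o\in C\setminus C^\circ$, let $\rho_o\in\Q$, and let $\Lambda_o$ be the Deligne lattice of $H$ with eigenvalues in $(\rho_o-1,\rho_o]$, with the induced filtration $F$. Let $\LL$ be invertible on $C$, and let $\varphi:Q_pH\to\LL|_{C^\circ}$ be non-zero with $\varphi(F_p\Lambda_o)\subset\LL_o$ for all $o$. Then $\deg\LL\ge-\sum_o\rho_o$.}
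\ms\nin
{\it Proof.} Extending $\varphi$ by zero, we may assume $H$ is the whole variation. Take the least $k$ with $\varphi(F_pW_kH)\ne0$. Then $\varphi$ induces a non-zero map on $Q_p\Gr^W_kH$. This map satisfies the same hypothesis, because $F_p$ of a Deligne lattice of $W_kH$ surjects onto $F_p$ of the corresponding lattice of $\Gr_k^WH$ by the compatibility of $F,W,V$ [Sa2, 2.2.1]. So we may assume $H$ is pure and polarized.
\sk
For a local generator $\ell$ of $\LL$, write $\varphi=\varphi_\ell\otimes\ell$. Then $\varphi_\ell$ is a holomorphic section of $\Gr^FH^\vee$ killed by the Higgs field. By Griffiths' curvature formula, $\log|\varphi_\ell|$ is subharmonic for the Hodge norm ([Gr]; see also [Br, Section~5]). Let $z$ be a coordinate at $o\in C\setminus C^\circ$. By hypothesis $\varphi_\ell$ lifts to a section of $\Lambda_o^\vee$, whose residue has eigenvalues $\ge-\rho_o$. Schmid's estimate [Sch, Theorem~6.6] gives $|\varphi_\ell|=O(|z|^{-\rho_o}|\log|z||^a)$ for some $a$. Therefore $\log|\varphi_\ell|+\rho_o\log|z|$ extends subharmonically across $o$. The singular metric $|\ell|:=|\varphi_\ell|^{-1}$ on $\LL$ thus has first Chern current $\ge-\sum_o\rho_o\delta_o$, and we integrate over $C$.
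\ms\nin
{\bf 1.4.~Lemma.} {\it Let $N$ be a vector bundle on $C$ with slopes $d_1\le\dots\le d_r$, and let $\ep>0$. After pull-back by a suitable finite covering, of degree $b$ say, each of the following can be arranged.
\sk
{\rm(i)} $N$ has an invertible quotient of degree $\le b(d_1+\ep)$.
\sk
{\rm(ii)} $N$ has a full flag whose graded pieces, in some order, have degrees $\ge b(d_i-\ep)$.}
\ms\nin
{\it Proof.} Slopes are multiplied by $b$ under the covering. The $\Q$-twist $N\langle-\delta\rangle$ is nef exactly when $\delta\le d_1$ [La, Section~6.4], which gives (i). For (ii) we use induction on $r$, and may assume $N$ is semistable of slope $d$. Take a quotient as in (i) for $\ep/2$. Its degree is $\ge bd$. The slopes of its kernel are $\le bd$, with sum $\ge b((r-1)d-\ep/2)$, so they are all $\ge b(d-\ep/2)$. Apply the inductive hypothesis to the kernel.

\bs\bs
\centerline{\bf 2. Proof of Theorem~2}
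\bs\nin
We first treat an embedded curve with a flag on its normal bundle. Neutral fields are carried along, since they are needed both to pass from $g^*\Theta_Y$ to $N_g$ and in Section~4.
\ms\nin
{\bf 2.1.~Specialization of functionals.}
Let $C\subset S$ be a closed embedding, $(M,F)$ of Hodge type on $S$, and $\LL$ invertible on $C$. By a {\it functional} we mean a non-zero $\OO_S$-linear map $\varphi:F_pM\to\LL$ vanishing on $F_1\DD_S\cdot F_{p-1}M$.
\sk
Let $Z\supset C$ be smooth and closed in $S$, and take $V$ along $Z$. By (V3), $\varphi(F_pV_t)=0$ for $t<0$. So there is a least $t$ with $\varphi(F_pV_t)\ne0$. Define $\varphi':F_p\Gr^VM\to\LL$ to be the induced map on $F_p\Gr^V_tM$ and zero on the other summands. Then
$$\text{$\varphi'$ is a functional of $\Gr^V(M,F)$,}\leqno(2.1.1)$$
where $C$ lies in the zero section of the normal bundle of $Z$. Indeed, $\varphi$ kills $I_ZF_pM$, which gives the linearity. Moreover the operators of order $\le1$ on the normal bundle are sums of symbols of operators $P\in F_1\DD_S\cap V_k\DD_S$, and $\varphi$ kills $P(F_{p-1}V_{t-k})$.
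\ms\nin
{\bf 2.2.~Proposition.} {\it Let $\varphi$ be a functional of order $t$ along $C\subset S$. Let $0=N_0\subset\dots\subset N_r$ be a full flag of subbundles of the normal bundle of $C$, and $L_i=N_i/N_{i-1}$. Assume $N_k$ is generically spanned by the classes of neutral fields. Then there is $w\in[0,1]^r$ with}
$$w_1=\dots=w_k=0,\qquad\textstyle\sum_iw_i=t,\qquad\deg\LL\ge\sum_iw_i\deg L_i.$$
\ms\nin
{\it Proof. Step 1: reduction to a sum of line bundles.} Let $S_j$ be the total space of $N_j\oplus L_{j+1}\oplus\dots\oplus L_r$. We view modules on $S_j$ as quasi-coherent sheaves on $C$. Call a filtered module on $S_j$ {\it graded} if it is the direct sum of the simultaneous generalized eigenspaces of the Euler fields of these $r-j+1$ summands, and each $F_q$ is the sum of its intersections with the eigenspaces.
\sk
For $j=r,\dots,1$ we construct a graded module $M_j$ of Hodge type on $S_j$, with a functional $\varphi_j$ supported on one eigenspace, on which the sum of the Euler fields has eigenvalue $-t$. For $j=r$, apply (V2) and (2.1.1) with $Z=C$. Given $M_j$, apply them to the divisor of $S_j$ defined by $N_{j-1}\subset N_j$, whose normal bundle has total space $S_{j-1}$. The Euler fields are tangent to this divisor. So they preserve each $V_\alpha M_j$, which is therefore homogeneous. The Euler field of $N_j$ specializes to the sum of those of $N_{j-1}$ and $L_j$. Hence $M_{j-1}$ and $\varphi_{j-1}$ have the required properties.
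\sk
Now $S_1$ is the total space of $\bigoplus_iL_i$, with Euler fields $\theta_i$. Write $M_1=\bigoplus_vH_v$ with $\theta_i+v_i$ locally nilpotent on $H_v$. The functional $\varphi_1$ is supported on one summand $H_w$, and $\sum_iw_i=t$.
\ms\nin
{\it Step 2: the weights.} Locally on $C$, choose generators of the $L_i$, and let $x_i$ be the dual coordinates, so that $\theta_i=x_i\dd_i$. As for any monodromic module, the filtration $V$ along $x_i=0$ is given by the grading: $V_\alpha M_1=\bigoplus_{v_i\le\alpha}H_v$. If $w_i<0$, then $F_pH_w\subset x_iF_pM_1$ by (V3). If $w_i>1$, then $F_pH_w\subset\dd_iF_{p-1}M_1$ by (V4). Either would force $\varphi_1=0$. So $w\in[0,1]^r$.
\sk
Near a general point $o\in C$, take a frame of $N_r$ adapted to the flag. It gives fiber coordinates $x_1,\dots,x_r$ on every $S_j$. By (1.2), $\dd_1,\dots,\dd_k$ act locally nilpotently on the stalk of $M_r$ at $o$, being $\OO_C$-linear combinations of commuting operators with this property. The property passes to each $\Gr^V$, hence to $M_1$. The stalk of $H_w$ at $o$ is non-zero, since $\varphi_1$ is a non-zero map to an invertible sheaf. As $x_i^l\dd_i^l=\theta_i(\theta_i-1)\cdots(\theta_i-l+1)$, we find that $-w_i$ is a non-negative integer for $i\le k$. So $w_i=0$ for $i\le k$.
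\ms\nin
{\it Step 3: the degree.} A choice $s=(s_i)$ of generators of the $L_i$ on an open subset of $C$ gives a connection $\nabla^s$ on $H_w$, by differentiating with the $x_i$ fixed. Applying (V4) to $x_r,\dots,x_1$ in turn, we see that $(H_w,\nabla^s,F)$ is of Hodge type. If $s_i=u_is'_i$, the chain rule gives
$$\nabla^s=\nabla^{s'}+\textstyle\sum_i\theta_i\,du_i/u_i.\leqno(2.2.1)$$
Fix $s$ on a dense open subset $C^\circ$, so small that $(H_w,\nabla^s,F)$ is a direct factor of an admissible variation there. Near $o\in C\setminus C^\circ$, choose generators $s'$, and let $\Lambda_o$ be the lattice $V_{<1}$ of $(H_w,\nabla^{s'})$ at $o$. By (V4), a section of $\Lambda_o$ lying generically in $F_p$ belongs to $F_pH_w$. So $\varphi_1(F_p\Lambda_o)\subset\LL_o$.
\sk
The operators $\theta_i+w_i$ are commuting, horizontal and locally nilpotent. They therefore preserve $\Lambda_o$ and commute with the residue of $\nabla^{s'}$. By (2.2.1), $\Lambda_o$ is the Deligne lattice of $\nabla^s$ with eigenvalues in $(\rho_o-1,\rho_o]$, where $\rho_o=-\sum_iw_i\ord_os_i$. Lemma~(1.3) now gives $\deg\LL\ge\sum_iw_i\deg L_i$, and the proposition is proved.
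\ms
Theorem~2 is the case of the next statement in which no neutral field is used.
\ms\nin
{\bf 2.3.~Theorem.} {\it Let $(M,F)$ be of Hodge type on $Y$, let $g:C\to Y$ be non-constant, and let $\varphi:g^*Q_pM\to\LL$ be non-zero of order $t$. Let $K\subset g^*\Theta_Y$ be a subbundle generically spanned by the image of $\Theta_C$ and by some neutral fields defined near the generic point of $g(C)$. Put $N=g^*\Theta_Y/K$. Then $0\le t\le\operatorname{rk}N$ and $\deg\LL\ge P_N(t)$.}
\ms\nin
{\it Proof.} Let $d_i$ be the slopes of $N$, and fix $\ep>0$. A finite covering of $C$ does not change $t$. Replace $C$ by a covering of degree $b$ as in Lemma~(1.4)(ii), and extend the resulting flag of $N$ by any full flag of $K$ to a flag of $g^*\Theta_Y$.
\sk
Embed $C$ in $S=C\times Y$ as the graph of $g$. Its normal bundle is $g^*\Theta_Y$, and $\varphi$ defines a functional of $\OO_C\boxtimes M$. The given neutral fields remain neutral. A non-zero local vector field $\zeta$ on the factor $C$ is neutral too, and its class in the normal bundle is $-dg(\zeta)$. So $K$ is generically spanned by classes of neutral fields. Apply (1.2.1) to $\zeta$ at a general point of the graph, with $(S_0,Z_0,M_0)=(Y,g(C),M)$. Since the functional kills the multiples of $z$, its order along the graph is again $t$.
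\sk
Proposition~(2.2) gives weights $w_i\in[0,1]$ on the graded pieces of $N$ with sum $t$. Hence $0\le t\le\operatorname{rk}N$. Dividing the degree inequality by $b$, we get on the original curve
$$\deg\LL\ge\textstyle\sum_iw_i(d_i-\ep)\ge P_N(t)-t\ep.$$
Letting $\ep\to0$ completes the proof.
\ms\nin
{\bf 2.4.~Remarks.} (i) Let $H$ be an admissible variation outside a normal crossing divisor $E$, with Deligne extension $\Lambda$ for the interval $(-1,0]$, and let $M=j_!H$. By [Sa2, 3.10--11], $Q_pM$ is the cokernel of the logarithmic Higgs field
$$\Theta_Y(-\log E)\otimes\Gr^F_{p-1}\Lambda\to\Gr_p^F\Lambda.$$
At a general point of $Z=g(C)$, choose coordinates in which $Z$ is an axis and $E$ is a union of coordinate hyperplanes $E_j\supset Z$. Then $\theta$ acts on $\Lambda/I_Z\Lambda$ as the sum of the residues. If $-\alpha_j$ is the least eigenvalue along $E_j$, then (V1) gives $\ord\varphi\le\sum_j\alpha_j$. In the unipotent case every $Q_pM$ is therefore semi-positive. For the first non-zero step of $F$ this is [FFS, Theorem~3].
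\sk
(ii) Step~3 of (2.2) is the mechanism used by Yun [Yu] along the components of a simple normal crossing divisor, where it is phrased in terms of twisted Hodge modules. In that situation his bound can be finer than ours, as it records which residue belongs to which normal direction. It also allows real exponents.

\bs\bs
\centerline{\bf 3. Proof of Theorem~1 in case (a)}
\bs\nin
Here we compare the filtration $V$ with projective dimensions and with log canonical thresholds. For an slc pair $(X,\Delta)$ and a prime divisor $E$ over the normalization of $X$, let $A(E)$ be the log discrepancy, the conductor being included in the boundary. For an ideal $I$ and $c>0$, the triple $(X,\Delta,I^c)$ is slc if $I\OO_X$ is non-zero on every component and $A(E)\ge c\ord_EI$ for all $E$.
\ms\nin
{\bf 3.1.~Lemma.} {\it Let $(M,F)$ be of Hodge type on $Y$, and take $V$ along a point $y$. If $F_pM\subset V_tM$ near $y$, then $\pd(F_pM)_y\le t$.}
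\ms\nin
{\it Proof.} We argue as in [LL]. Let $j>t$ be an integer, and take $\ep>0$ with $j-\ep\ge t$. The exact complex (V3) ending in $F_pV_{-\ep}$ is a subcomplex of the Koszul complex of $F_pM$, and the two agree in degrees $\ge j$. So ${\rm Tor}_j(F_pM,\C(y))=0$.
\ms
The next lemma is a variant of one inclusion in [BMS, Theorem~1]. For a rational form $\sigma$ of top degree, put $a_E(\sigma)=1+\ord_E\sigma$, computed on a smooth model containing $E$.
\ms\nin
{\bf 3.2.~Lemma.} {\it Let $f:X\to S$ be a projective morphism of smooth quasi-projective varieties, and $D\subset X$ a reduced simple normal crossing divisor. Let $(M,F)$ be the left module associated with $\HH^if_+\omega_X(*D)$, indexed so that $F_{-1}M=0$ and $F_0M=R^if_*\omega_{X/S}(D)$. Let $Z\subset S$ be smooth and closed of codimension $r$, containing the image of no component of $X$, and let $c>0$ be rational.
\sk
{\rm(i)} If $i=0$ and $\sigma\in F_0M$ satisfies $a_E(\sigma)\ge c\ord_EI_Z$ for all $E$ over $X$, then $\sigma\in V_{r-c}M$.
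\sk
{\rm(ii)} If $D=\emptyset$ and $(X,I_Z^c)$ is log canonical, then $F_0M\subset V_{r-c}M$.}
\ms\nin
{\it Proof.} The question is local on $S$, and we trivialize $\omega_S$. Let $\pi:X'\to X$ be a log resolution of $D$ and $I_Z$, with $D'=\pi^{-1}(D)$ and $I_Z\OO_{X'}=\OO(-G)$. Let $\JJ\subset\omega_{X'}(D')$ consist of the forms with $a_E\ge c\ord_EG$ for each component $E$ of $G$. The trace map
$$\HH^i(f\pi)_+\omega_{X'}(*D')\to\HH^if_+\omega_X(*D)$$
is $\DD$-linear, so it preserves $V$. In (i), $\sigma$ is the trace of $\pi^*\sigma\in(f\pi)_*\JJ$. In (ii) we have $\pi^*\omega_X\subset\JJ$, and the trace induces an isomorphism $R^i(f\pi)_*\pi^*\omega_X\to R^if_*\omega_X$. So it suffices to show that $R^i(f\pi)_*\JJ$ maps to $V_{r-c}$.
\sk
Embed $X'$ by its graph in $\overline X{}'\times S$, where $\overline X{}'$ is a smooth projective compactification. By [BMS, Proposition~3.2], the filtration $V$ on the direct image is induced by the filtration $V$ along $\overline X{}'\times Z$. It remains to prove $\JJ\delta\subset V_{r-c}$ near each point of $G$, where $\delta$ is the delta function of the graph.
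\sk
Choose coordinates $x$ on $X'$ with $G={\rm div}(x^h)$ and with $\JJ$ generated by $\prod_kx_k^{\gamma_k-1}dx$. Then $\gamma_k\ge ch_k$ whenever $h_k>0$. Let $y_j$ be coordinates on $S$ with $Z=\{y_1=\dots=y_r=0\}$. Change $y_1,\dots,y_r$ by an invertible matrix of functions of $x$, and translate the other $y_j$ by functions of $x$. We can arrange in this way that the graph is given by $y_1=x^h$ and $y_j=0$ for $j>1$. Put $u=\prod_kx_k^{\gamma_k-1}\delta$ and $s=-\theta-r$. Since $y_j\delta=0$ for $j>1$, the operator $s$ acts on $\C[s]u$ as $-\dd_{y_1}y_1$. The usual formula for a monomial reads
$$\dd_x^h\,y_1u=\prod_k\prod_{l=1}^{h_k}(h_ks+\gamma_k-1+l)\,u.$$
The left side lies in $V_{-1}\DD\cdot u$. The roots on the right satisfy $s\le-c$, that is, $\theta\ge c-r$. So $u\in V_{r-c}$ by (V1).
\ms\nin
{\bf 3.3.~Lemma.} {\it In the notation of the introduction, assume $(X,\Delta,\mm_y^c)$ is slc, where $c>0$ and $y=g(o)$. Let $S\to C\times Y$ be smooth of relative dimension $q$, and let $\Gamma'\subset S$ be a lifting of the graph $\Gamma$ of $g$. Let $(X_S,\Delta_S)$ be the base change by $S\to Y$. Then $(X_S,\Delta_S,I_{\Gamma'}^{c+q})$ is slc over a neighborhood of $o\in\Gamma'$.}
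\ms\nin
{\it Proof.} The ideal $I_\Gamma$ restricts to $\mm_y\OO_X$ on $\{o\}\times X$. Inversion of adjunction [Kk], applied on the normalization, shows that $(C\times X,C\times\Delta,I_\Gamma^c)$ is slc near $\{o\}\times X$. As $f$ is proper, this holds over a neighborhood of $(o,y)$. Locally $I_{\Gamma'}=I_\Gamma+(z_1,\dots,z_q)$ for relative coordinates $z_i$ of $S$ over $C\times Y$. The pulled-back triple stays slc after adding $\sum_i{\rm div}(z_i)$. Therefore
$$A(E)\ge c\ord_EI_\Gamma+\textstyle\sum_i\ord_Ez_i\ge(c+q)\ord_EI_{\Gamma'}.$$
\ms\nin
{\bf 3.4.~End of the proof in case (a).}
By [FFS, Corollary~1], $\FF$ has a finite filtration whose graded pieces are direct factors of sums of the sheaves $R^if_*\omega_{T/Y}$, where $T$ runs over the smooth closed strata of $(X,\Delta)$. Both inequalities pass to extensions and direct factors. Put $c=n-\nu(y)$. If $c>0$, then $(T,\mm_y^c)$ is log canonical by adjunction. As $\beta_{N_g}$ is non-increasing, we may assume $X$ is smooth and $\Delta=0$. Then $\FF=F_0M=Q_0M$ with $M$ as in (3.2).
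\sk
If $c=0$, the first inequality is trivial and the second follows from Theorem~2. Let $c>0$. Lemma~(3.2)(ii) for $Z=\{y\}$ and Lemma~(3.1) give the first inequality. For the second, consider $\OO_C\boxtimes M$ on $C\times Y$. By Lemmas~(3.3) and (3.2)(ii), its $F_0$ lies in $V_{\nu(y)}$ along $\Gamma$ near $o$. So every non-zero $\varphi:g^*\FF\to\LL$ has order $t\le\nu(y)$ along $\Gamma$. Apply Theorem~(2.3) to $\Gamma\subset C\times Y$ with the neutral field coming from $C$. Then $N=N_g$, and
$$\deg\LL\ge P_{N_g}(t)\ge\beta_{N_g}(\nu(y)).$$
The same holds on all finite coverings of $C$, and Lemma~(1.4)(i) yields the bound for $\mu_{\min}$.

\bs\bs
\centerline{\bf 4. Proof of Theorem~1 in case (b)}
\bs\nin
We realize a twist of $\FF$ as the first step of a Hodge filtration, using a section of a tensor power of $\FF$. We then construct a base on which the necessary sections exist.
\ms\nin
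{\bf 4.1.~The module attached to a section.}
Consider the situation (b) over a smooth quasi-projective base $S$, and put $d=\dim X$. Let $B$ be invertible on $S$, let $s$ be a section of $(L\otimes f^*B^m)^k$ with $k>0$, and put $L'=L\otimes f^*B^{m-1}$. Let $U\subset X\setminus{\rm Supp}\,\Delta$ be the open set where $s^{m-1}$ does not vanish and $X$ is smooth or has a double normal crossing. (If $m=1$, then $s^{m-1}=1$, and $s$ is to be ignored in what follows.)
\sk
On $U$, division by $s^{(m-1)e}$ identifies $L'^{\,kme}$ with $\omega_{U/S}^{kme}$. This defines an \'etale cyclic covering $U^+\to U$. Sections $\sigma$ of $L'|_U$ correspond to sections $\sigma^+$ of $\omega_{U^+/S}$ transforming by a fixed character $\chi$. For a prime divisor $E$ over a component of $X$ meeting $U$, put
$$\lambda_E(\sigma)=A(E)+\ord_E\sigma-\tfrac{m-1}{km}\ord_Es.\leqno(4.1.1)$$
If $E^+$ is a divisor of the covering lying over $E$ with ramification index $b$, then $a_{E^+}(\sigma^+)=b\,\lambda_E(\sigma)$.
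\sk
Let $U_1^+$ be the smooth locus of $U^+$. Write $f^+$, $f_1^+$ for the maps of $U^+$, $U_1^+$ to $S$. We define $(M,F)$ as the $\chi$-part of the left module underlying the image of the morphism of mixed Hodge modules
$$H^0f^+_*(\D\Q_{U^+}[-d])\to H^0f^+_{1*}(\D\Q_{U_1^+}[-d]),$$
with $F$ indexed as in (3.2). It is of Hodge type, and its formation commutes with smooth base change. We have $F_{-1}M=0$, and
$$F_0M=\{\sigma\in(f|_U)_*L'\mid\lambda_E(\sigma)\ge0\ \text{for all}\ E\}.\leqno(4.1.2)$$
\sk
Indeed, $\D\Q_{U^+}[-d]$ is a mixed Hodge submodule of the open direct image of $\D\Q_{U^+_1}[-d]$. Its first Hodge step, as a right module, is $\omega_{U^+}$, by [FFS, Theorem~1] applied \'etale locally. Take the open direct images of both to a compactification of $U^+$, projective over $S$, with Cartier boundary. We get an inclusion $\M\subset\M_1$, strict for $F$, whose cokernel has no section supported on the boundary. So $F_0\M$ consists of the sections of $F_0\M_1$ whose restriction lies in $\omega_{U^+}$. On $F_0$, the functor $H^0$ of the projective direct image is the sheaf-theoretic direct image [FFS, (1.1.3)]. For $\M_1$ it gives the forms on $U_1^+$ with logarithmic poles at infinity. Strictness of morphisms now gives (4.1.2).
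\ms\nin
{\bf 4.2.~Proposition.} {\it Let $Z\subset S$ be smooth and closed of codimension $r$. Suppose a finite-dimensional space of sections generates $(\FF\otimes B^m)^{\otimes k}$, and let $s$ be induced by a general element of this space. Then $F_0M=\FF\otimes B^{m-1}$. Moreover $F_0M\subset V_{r-c}M$ on any open set over which $(X,\Delta,I_Z^c)$ is slc, where $c>0$ is rational.}
\ms\nin
{\it Proof.} Let $\sigma$ belong to the right side of (4.1.2), and extend it by zero on the components not meeting $U$. Since $X$ satisfies $S_2$, it is enough to check that $\sigma$ is regular at each point $E\notin U$ of codimension one. If $X$ is smooth at $E$, then $A(E)\le1$, and either $A(E)<1$ or $s^{m-1}$ vanishes at $E$. So (4.1.1) gives $\ord_E\sigma>-1$. If $X$ is nodal at $E$, then $s^{m-1}$ vanishes there and $A=0$ on both branches. So $\sigma$ vanishes at $E$ on both branches, and is regular. Thus $\sigma\in f_*L'$.
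\sk
Conversely, let $\sigma\in f_*L'$. As $s$ is general, $\sigma$ vanishes on the components not meeting $U$, so it is determined by $\sigma|_U$. On the other components, take a log resolution of the pair, of $I_Z$, and of the base ideal of $f^*\FF\to L$. If $G$ is the divisor of this base ideal, then ${\rm div}(s)=kG+H$, where $H$ is a general member of a free linear system. Since $\ord_E\sigma\ge\ord_EG$, we get
$$\lambda_E(\sigma)\ge A(E)-\ord_EH.$$
By Bertini's theorem the right side is $\ge0$ for all $E$. It is $\ge c\ord_EI_Z$ over any open set where $(X,\Delta,I_Z^c)$ is slc. The first fact gives $\sigma\in F_0M$. The second gives $\sigma\in V_{r-c}M$ by Lemma~(3.2)(i), applied to a normal crossing compactification of $U_1^+$ over $S$, because the filtration $V$ of a submodule is the induced one.
\ms\nin
{\bf 4.3.~Lemma.} {\it Let $\Gamma$ be a smooth projective curve in a smooth quasi-projective variety $T$. Let $\EE\to\GG$ be a surjection of coherent sheaves on $T$ with $\EE$ locally free, and let $\bar s\in H^0(\Gamma,\GG|_\Gamma)$. Then there are an $\EE$-torsor $\pi:S\to T'$ over a neighborhood $T'$ of $\Gamma$, a lifting $\Gamma'\subset S$ of $\Gamma$, and a section of $\pi^*\GG$ restricting to $\bar s$ on $\Gamma'$. Locally over $T'$, the variety $S$ is the total space of $\EE$, and this section is the image of the tautological one.}
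\ms\nin
{\it Proof.} Cover $\Gamma$ by two affine open subsets $T_1,T_2$ of $T$, and let $T'$ be their union. Lift $\bar s$ to sections $v_j\in H^0(T_j,\EE)$. On the affine variety $T_1\cap T_2$, the image of $v_1-v_2$ lies in $I_\Gamma\GG$. So $v_1-v_2\equiv\kappa$ modulo $I_\Gamma\EE$ for some section $\kappa$ of ${\rm Ker}(\EE\to\GG)$. Glue the total spaces of $\EE|_{T_2}$ and $\EE|_{T_1}$ by $v\mapsto v+\kappa$. The images of the tautological sections in $\GG$ then agree, and the $v_j|_\Gamma$ glue to $\Gamma'$.
\ms\nin
{\bf 4.4.~End of the proof in case (b).}
For the first inequality we may assume $\nu(y)<n$. Apply Proposition~(4.2) on an affine neighborhood of $y$, with $B$ trivial, $k=1$ and $Z=\{y\}$, and use Lemma~(3.1).
\sk
For the second, put $\beta=\beta_{N_g}(\nu(y))$ and $\mu=\mu_{\min}(g^*\FF)$, and assume $\mu<\infty$. We claim that for any invertible sheaf $B$ on $C$ with $\mu+m\deg B>0$, and any invertible quotient $\LL$ of $g^*\FF$, we have
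$$\deg\LL+(m-1)\deg B\ge\beta.\leqno(4.4.1)$$
This suffices. Indeed, by Lemma~(1.4)(i), on a suitable covering of large degree $b$ we can choose $\LL$ and $B$ with
$$\deg\LL\le b(\mu+\ep),\qquad-b\mu<m\deg B\le b(\ep-\mu).$$
Then (4.4.1) for this covering gives $\mu/m+2\ep\ge\beta$.
\sk
To prove the claim, take $k$ so large that $(g^*\FF\otimes B^m)^{\otimes k}$ is generated by global sections $\bar s_1,\dots,\bar s_l$. Choose a surjection $\EE_0\to\GG_0:=(\FF^{\otimes k})^{\oplus l}$ on $Y$ with $\EE_0$ locally free. Apply Lemma~(4.3) to the graph $\Gamma\subset C\times Y$, with
$$\EE=B^{km}\boxtimes\EE_0,\qquad\GG=B^{km}\boxtimes\GG_0,\qquad\bar s=(\bar s_1,\dots,\bar s_l).$$
We get $\Gamma'\subset S$, where $S$ is smooth over $Y$. The pair $(X_S,\Delta_S)$ is slc, and the direct image of the pull-back of $L$ is the pull-back $\FF_S$ of $\FF$. After shrinking $S$ around $\Gamma'$, the $l$ extended sections generate $(\FF_S\otimes B^m)^{\otimes k}$. Proposition~(4.2) with $Z=\Gamma'$ gives a module $M$ with $Q_0M=\FF_S\otimes B^{m-1}$. The quotient $\LL$ defines a functional with values in $\LL\otimes B^{m-1}$, of order $t$ say. If $\nu(y)<n$, then Lemma~(3.3), with $c=n-\nu(y)$ and $q=\operatorname{rk}\EE$, shows
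$$t\le(n+q)-(c+q)=\nu(y).$$
Since $\beta_{N_g}$ is non-increasing, and constant on $[n-1,\infty)$, we have $\beta_{N_g}(t)\ge\beta$ in all cases.
\sk
Near the generic point of $\Gamma'$, trivialize $B$ and identify $S$ with an open subset of the product of $C$ and the total space of $\EE_0$. The data defining $M$ come from the second factor, so a vector field on $C$ is neutral. Let $\kappa$ be a nowhere vanishing local section of ${\rm Ker}(\EE_0\to\GG_0)$. The data even come from the total space of $\EE_0/\OO_Y\kappa$, so the translation field $\kappa$ is neutral too. Let $K\subset\Theta_S|_{\Gamma'}$ be the subbundle generically spanned by these fields and $\Theta_{\Gamma'}$, and let $N$ be the quotient. The differential of $S\to Y$ gives an exact sequence
$$0\to N'\to N\to N_g\to0,$$
and the vertical tangent bundle $\EE|_\Gamma$ maps generically onto $N'$. By the choice of $K$, this map factors through $\GG|_\Gamma$, which is globally generated. Hence $N'$ has no negative slope.
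\sk
For integers $j$ we have $P_N(j)=\mu_{\min}(\mw^jN)$. Filtering $\mw^jN$ and interpolating linearly, we get $P_N\ge P_{N'\oplus N_g}$. Theorem~(2.3) therefore gives
$$\deg\LL+(m-1)\deg B\ge P_N(t)\ge P_{N'\oplus N_g}(t)\ge\beta_{N_g}(t)\ge\beta.$$
This proves (4.4.1), and with it Theorem~1.

\bs\bs
\centerline{\bf 5. Proof of Theorem~3 and of the corollaries}
\bs\nin
The extremal examples are built from coordinate subspaces of a sum of line bundles.
\ms\nin
{\bf 5.1.~Proof of Theorem~3.}
Write $N=\bigoplus_i\OO(d_i)$ with $d_1\le\dots\le d_{n-1}$, and let $x_i$ be the fiber coordinates. Write $t=k+j/b$, where $k=\lfloor t\rfloor$ and $j/b$ is in lowest terms. Let $X_0=\{x_1=\dots=x_k=0\}\subset Y$. Then $\omega_{X_0/Y}$ has degree $d_1+\dots+d_k$ on the zero section. If $t$ is an integer, the factor $x_{k+1}$ is to be omitted below.
\sk
(i) By hypothesis $b$ divides $d_{k+1}$. So there is a smooth cyclic covering $X\to X_0$ given by $z^b=x_{k+1}$. Let $M$ be the direct image of $\OO_X$ on $Y$, with first Hodge step $f_*\omega_{X/Y}$. The restriction of this sheaf to the zero section is a sum of $b$ invertible sheaves, locally generated by
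$$x_{k+1}^{-a/b}\,\delta(x_1)\cdots\delta(x_k)\qquad(0\le a<b).$$
The $a$-th summand has degree $d_1+\dots+d_k+(a/b)d_{k+1}$, and $\theta$ acts on its generator by $-(k+a/b)$. As $M$ is monodromic, $V$ is given by the grading. The projection to the summand $a=j$ thus has order $t$ and degree $P_N(t)$.
\sk
(ii) Take $X=X_0$, $\Delta=(j/b)\,{\rm div}(x_{k+1})$, and $L=\OO_X(m(K_{X/Y}+\Delta))$. For $y$ on the zero section, the threshold of $\mm_y$ is $n-k-j/b$, so $\nu(y)=t$. The sheaf $\FF$ is invertible on $X_0$, so $\pd\FF_y=k$. Finally $\deg g^*\FF=mP_N(t)=m\beta_N(t)$, since $P_N$ is non-increasing.
\ms\nin
{\bf 5.2.~Proof of Corollaries~1 and~2.}
Corollary~1 follows from Theorem~1, because $\beta_N(0)=0$ for every $N$, and $\beta_N$ vanishes identically if $N$ is nef. If $\Theta_Y$ is nef, so is every $N_g$, which gives the first half of Corollary~2. For the second half, the minimum of $P_{N_g}$ is attained at an integer $j$, and $\mw^jN_g$ is a quotient of $g^*(\Omega_Y^{n-j}\otimes\omega_Y^{-1})$. If $\Omega^1_Y$ is nef, this gives $\beta_{N_g}\ge-\deg g^*\omega_Y$.
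\ms\nin
{\bf 5.3.~Remarks.} (i) For the covering in (5.1)(i) we have $\nu=k+1-1/b$ along the zero section. If $N$ has no positive slope, the summand $a=b-1$ shows that the slope bound of Theorem~1 is attained also in case (a), with $X$ smooth and $\Delta=0$.
\sk
(ii) A weakly semistable morphism in the sense of [AK] is locally stable, since the pull-back of a coordinate divisor adapted to the boundary is reduced and toroidal. Its total space has canonical Gorenstein singularities. So, by [AK] and Corollary~1, every surjective morphism of smooth projective varieties with connected fibers admits a generically finite base change $Y'\to Y$, with $Y'$ smooth and projective, such that the following holds. For any resolution $f':X'\to Y'$ of the main component, $f'_*\omega_{X'/Y'}^m$ is locally free and semi-positive for all $m>0$. This is the statement of [Fn2, Conjecture~3.8].
\sk
(iii) Our arguments are algebraic in their setting and use quasi-unipotence. We make no assertion for K\"ahler morphisms or for variations with irrational exponents.

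\begin{thebibliography}{BMS}
\bibitem[AK]{AK} D.~Abramovich and K.~Karu, Weak semistable reduction in characteristic $0$, Invent. Math. 139 (2000).
\bibitem[Br]{Br} Y.~Brunebarbe, Semi-positivity from Higgs bundles, arXiv:1707.08495.
\bibitem[BMS]{BMS} N.~Budur, M.~Musta\c t\u a and M.~Saito, Bernstein--Sato polynomials of arbitrary varieties, Compos. Math. 142 (2006).
\bibitem[CD]{CD} Q.~Chen and B.~Dirks, On $V$-filtration, Hodge filtration and Fourier transform, Selecta Math. 29 (2023); arXiv:2111.04622.
\bibitem[Fn1]{Fn1} O.~Fujino, Direct images of relative pluricanonical bundles, Algebr. Geom. 3 (2016), with corrigendum.
\bibitem[Fn2]{Fn2} O.~Fujino, On semipositivity, injectivity and vanishing theorems, arXiv:1503.06503.
\bibitem[Fn3]{Fn3} O.~Fujino, Semipositivity theorems for moduli problems, Ann. of Math. 187 (2018).
\bibitem[FF]{FF} O.~Fujino and T.~Fujisawa, Variations of mixed Hodge structure and semipositivity theorems, Publ. RIMS 50 (2014).
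\bibitem[FFS]{FFS} O.~Fujino, T.~Fujisawa and M.~Saito, Some remarks on the semi-positivity theorems, Publ. RIMS 50 (2014).
\bibitem[FT]{FT} O.~Fujino and S.~Takayama, Metric nefness of direct image sheaves under weakly semi-stable K\"ahler morphisms, arXiv:2611.10391.
\bibitem[Ft]{Ft} T.~Fujita, On K\"ahler fiber spaces over curves, J. Math. Soc. Japan 30 (1978).
\bibitem[Gr]{Gr} P.~Griffiths, Periods of integrals on algebraic manifolds III, Publ. Math. IH\'ES 38 (1970).
\bibitem[Kk]{Kk} M.~Kawakita, Inversion of adjunction on log canonicity, Invent. Math. 167 (2007).
\bibitem[Kaw]{Kaw} Y.~Kawamata, Characterization of abelian varieties, Compos. Math. 43 (1981).
\bibitem[La]{La} R.~Lazarsfeld, Positivity in algebraic geometry II, Springer, 2004.
\bibitem[LL]{LL} R.~Lazarsfeld and K.~Lee, Local syzygies of multiplier ideals, Invent. Math. 167 (2007).
\bibitem[PPS]{PPS} G.~Pareschi, M.~Popa and C.~Schnell, Hodge modules on complex tori and generic vanishing for compact K\"ahler manifolds, Geom. Topol. 21 (2017).
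\bibitem[PS]{PS} M.~Popa and C.~Schnell, On direct images of pluricanonical bundles, Algebra Number Theory 8 (2014).
\bibitem[Sa1]{Sa1} M.~Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).
\bibitem[Sa2]{Sa2} M.~Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).
\bibitem[Sch]{Sch} W.~Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973).
\bibitem[Yu]{Yu} Z.~Yun, On nefness of the lowest piece of Hodge modules, arXiv:2507.01731.
\bibitem[Zuo]{Zuo} K.~Zuo, On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications, Asian J. Math. 4 (2000).
\end{thebibliography}
\end{document}
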